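\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\vol}{\operatorname{vol}}

\title{Making manifolds symplectic away from a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a relative existence $h$-principle for symplectic forms with one conical singularity on compact manifolds of dimension $2n>4$. The boundary may be empty or carry an arbitrary symplectic germ, and the only condition on the formal data is that their volume be positive. It follows that the Eliashberg--Murphy $h$-principle for cobordisms extends to symplectic caps.
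\end{abstract}

\section{Introduction}

\subsubsection*{Symplectic cobordisms}

Let $(W,\om)$ be a compact connected symplectic manifold of dimension $2n$. A boundary component is \emph{positive} (resp.\ \emph{negative}) if near it $\om$ has a primitive $\lambda$ whose Liouville field points out of (resp.\ into) $W$. The restriction $\alpha$ of $\lambda$ to this component is a contact form, and we set $\vol(\alpha)=\int\alpha\wedge(d\alpha)^{n-1}>0$, using the contact orientation.

If such a primitive is given near every component, then $W$ is a \emph{symplectic cobordism} from $(\p_-W,\xi_-)$ to $(\p_+W,\xi_+)$. Extending $\lambda$ arbitrarily to $W$, we get its \emph{relative class} $a=[\om-d\lambda]\in H^2(W,\p W;\R)$. \emph{Liouville} cobordisms are those with $a=0$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_W\om^n=\langle a^n,[W]\rangle+\vol(\lambda|_{\p_+W})-\vol(\lambda|_{\p_-W}).
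\end{equation}
An \emph{almost symplectic cobordism} structure is a non-degenerate $2$-form $\eta$ which has the above form near $\p W$ but need not be closed elsewhere. Homotopies of such structures keep $\xi_\pm$ fixed.

Eliashberg and Murphy \cite{EM} proved that for $n>2$ every almost symplectic cobordism is homotopic to a Liouville one, provided that $\xi_-$ is overtwisted on some component and $\p_+W\ne\varnothing$. They left open whether $\p_+W\neq\varnothing$ is needed for the existence of a symplectic structure. Their construction also gives no control of scale. The negative boundary and the relative class must both be sufficiently small compared with the positive boundary. The following theorem replaces these restrictions by the inequality forced by \eqref{eq:stokes}.

\begin{theorem}\label{thm:cob}
Let $(W,\eta)$ be a connected almost symplectic cobordism of dimension $2n>4$, where $\p_+W$ may be empty. Suppose that $\xi_-$ is overtwisted on a component $Y_0$ of $\p_-W$. Fix a class $a\in H^2(W,\p W;\R)$, and contact forms $\alpha_+,\alpha_-,\alpha_0$ for the given structures on $\p_+W$, $\p_-W\setminus Y_0$ and $Y_0$. The following are equivalent:
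\begin{itemize}
\item[(i)] $\langle a^n,[W]\rangle+\vol(\alpha_+)-\vol(\alpha_-)>0$;
\item[(ii)] $\eta$ is homotopic to a symplectic cobordism structure with relative class $a$ and boundary forms $\alpha_+,\alpha_-,\eps\alpha_0$, for some $\eps>0$.
\end{itemize}
\end{theorem}

Taking $\p_+W=\varnothing$ and $\alpha_-$ small, we get the $h$-principle for caps.

\begin{cor}\label{cor:cap}
Let $(W,\eta)$ be as above, with $\p_+W=\varnothing$. A class $a\in H^2(W,\p W;\R)$ is realized by a symplectic cap of $(\p_-W,\xi_-)$ homotopic to $\eta$ if and only if $\langle a^n,[W]\rangle>0$.
\end{cor}

\subsubsection*{Conical singularities and arbitrary boundary germs}

A symplectic form on $W\setminus p$ has a \emph{conical singularity} at $p$ if on a punctured ball around $p$ it is isomorphic to $(S^{2n-1}\times(0,1],d(s\beta))$ for a contact form $\beta$. The contact sphere $(S^{2n-1},\ker\beta)$ is the \emph{link} of the singularity. Theorem \ref{thm:cob} will be deduced from our main result, which assumes nothing about the boundary.

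\begin{theorem}\label{thm:main}
Let $W$ be a compact connected manifold of dimension $2n>4$, with or without boundary, and let $p\in\Int W$. Let $\eta$ be a non-degenerate $2$-form on $W\setminus p$ and $\sigma$ a closed $2$-form on $W$, with $\eta=\sigma$ near $\p W$. Orient $W$ by $\eta^n$. Then
$$\int_W\sigma^n>0$$
if and only if there is a symplectic form $\om$ on $W\setminus p$ such that
\begin{itemize}
\item $\om$ has a conical singularity at $p$ with overtwisted link;
\item $\om=\sigma+d\nu$ for a $1$-form $\nu$ on $W\setminus p$ vanishing near $\p W$;
\item $\om$ is homotopic to $\eta$ through non-degenerate forms fixed near $\p W$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:closed}
Let $X$ be a closed connected manifold of dimension $2n>4$ with an almost complex structure $J$ on $X\setminus p$. Every class $a\in H^2(X;\R)$ with $a^n>0$ contains a symplectic form in the homotopy class of $J$ with a single conical singularity.
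\end{cor}

In \cite[Corollary 1.9]{EM} such a form is obtained only on the connected sum of $X$ with a closed symplectic manifold, and only after adding to $a$ a large multiple of the symplectic class of that manifold.

\begin{cor}\label{cor:embed}
Let $K,K'\subset\C^n$, $n>2$, be smoothly embedded closed $2n$-balls such that $K$ has smaller volume than $K'$. Then $K'$ has a symplectic form with one conical singularity, standard near $\p K'$, for which $K$ embeds symplectically into $K'$.
\end{cor}

\begin{proof}
Move $K$ into $\Int K'$ by a smooth isotopy, carrying its symplectic form along, and put $W=K'\setminus\Int K$. The germ along $\p W$ extends to an exact form $\sigma$, and $\int_W\sigma^n>0$ by Stokes' theorem. It also extends to a non-degenerate form on $W\setminus p$, which deformation retracts to the union of $\p W$ and an arc. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
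1. Theorem \ref{thm:main} is false for $n=2$. Applied to the standard $4$-ball, it would give a symplectic concordance from an overtwisted sphere to the standard one. This is excluded by \cite{MR}; see \cite[Proposition 1.10]{EM}.

2. By Corollary \ref{cor:embed} and Gromov's non-squeezing argument \cite{Gr85}, the singular point cannot in general be removed when $\p W\neq\varnothing$. For closed manifolds, its removal is the existence problem for symplectic structures, which we do not solve. We also prove no uniqueness statement.
\end{remark}

\subsubsection*{Plan of the proof}

Gromov's $h$-principle reduces Theorem \ref{thm:main} to an extension problem on a ball. We first solve this problem away from finitely many balls, or \emph{holes}, with contact type boundary. The negative holes can be merged into one conical point, so the difficulty lies in the positive ones.

We apply the theorem of \cite{EM} to $T^n\times D^n$ and pass to finite covers. This splits a positive hole into arbitrarily small round ones while multiplying the total volume by a constant \emph{which does not depend on their size}. The small positive holes are then glued to the negative holes left by removing Darboux balls. Positivity of the volume provides room for these balls.

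\subsubsection*{Historical remarks}

Every closed contact manifold has a symplectic cap. This is due to Etnyre and Honda \cite{EH} in dimension $3$, to \cite{EM} for overtwisted manifolds, and to Conway and Etnyre \cite{CoEt} and Lazarev \cite{La} in general. These results do not prescribe the topology of the cap.

The methods of \cite{EM} were carried over to conformal symplectic structures and foliations in \cite{BM,GT}. It is pointed out in \cite{GT} that Stokes' theorem prevents one from prescribing all the boundary forms. Other singularities have also been used to obtain existence theorems on closed manifolds: folds along hypersurfaces \cite{Ca} and, in dimension $4$ under the condition $a^2>0$, zeros along circles (see e.g.\ \cite{GK}).

Our proof uses the theorems of \cite{BEM} and \cite{EM} as input. The scheme of reducing to a ball and then filling it follows \cite{El89,BEM}. Section \ref{sec:product} borrows two devices from \cite[Section 3]{EM}: changing a Liouville form by a closed form, and leading a disc of singular points out to a positive boundary. The use of covers in Section \ref{sec:torus} is in the spirit of Kirby's torus trick \cite{Ki}.

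\section{Symplectic preliminaries}

A Liouville form near a hypersurface transverse to its Liouville field is determined, up to isotopy, by its restriction to the hypersurface. We use this to glue along boundary components with equal contact forms. Corners at which the Liouville field leaves through all adjacent faces, or enters through all of them, are rounded without comment. Volumes of symplectic manifolds are computed with $\om^n$.

\subsection{Overtwisted boundaries}

\begin{theorem}[\cite{El89,BEM}]\label{thm:BEM}
On a compact connected manifold of dimension $\ge3$, an almost contact structure which is contact near the boundary is homotopic, relative to the boundary, to an overtwisted contact structure.
\end{theorem}

A \emph{sutured} cobordism $R$ is one in which $\p_-R$ and $\p_+R$ may have a common boundary $\p^2R$, along which $R$ has a corner. The Liouville field is still required to enter through $\p_-R$ and to leave through $\p_+R$.

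\begin{theorem}[{\cite[Theorems 1.1 and 3.1]{EM}}]\label{thm:EM}
Let $(R,\eta)$ be a connected almost symplectic cobordism with $\p_+R\ne\varnothing$ and with $\xi_-$ overtwisted on at least one component. Suppose that either
\begin{itemize}
\item[(a)] $\dim R>4$ and $\p^2R=\varnothing$, or
\item[(b)] $\dim R\ge4$, $R$ is sutured, and $\xi_+$ is overtwisted on every component.
\end{itemize}
Then $\eta$ is homotopic to a Liouville cobordism structure inducing $\xi_\pm$.
\end{theorem}

In case (a), let $\alpha_\pm$ be any contact forms for $\xi_\pm$. By attaching cylindrical ends and cutting along graphs, we can make the boundary forms equal to $\alpha_+$ and $\eps\alpha_-$ for any sufficiently small $\eps>0$. After rescaling they become $\eps^{-1}\alpha_+$ and $\alpha_-$.

\subsection{Symplectic forms with holes}

\begin{definition}
A \emph{symplectic form with holes} on a manifold $N$ is a symplectic form on $N\setminus\bigcup\Int B_i$, where the \emph{holes} $B_i\subset\Int N$ are finitely many disjoint closed balls and each $\p B_i$ is a positive or a negative boundary component. The hole is called \emph{positive} or \emph{negative} accordingly. Its \emph{volume} is that of its contact form.

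A hole is \emph{round} if a diffeomorphism from it to a round ball in $\C^n$ takes this contact form to the standard one. A negative hole is \emph{formally trivial} if the symplectic form extends over it as a non-degenerate form.
\end{definition}

Removing a Darboux ball creates a round negative hole. Any negative hole can be given arbitrarily small volume by attaching a piece of the symplectization.

\begin{lemma}\label{lm:fill}
Let $R$ be a compact connected manifold of dimension $2n>4$ with connected non-empty boundary, and let $\lambda$ be a Liouville form near $\p R$. Suppose that $d\lambda$ extends to a non-degenerate form on the complement of a ball $B\subset\Int R$.
\begin{itemize}
\item[(a)] If the Liouville field points out of $R$, then $d\lambda$ extends to $R$ with a single hole, which is negative and has overtwisted boundary.
\item[(b)] If the Liouville field points into $R$, then $d\lambda$ extends to $R$ with one negative hole and one round positive hole.
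\end{itemize}
\end{lemma}

\begin{proof}
(a) Realize the almost contact structure induced on $\p B$ by an overtwisted one, and apply Theorem \ref{thm:EM}(a) to $R\setminus\Int B$.

(b) Choose disjoint balls $B',B''\subset\Int B$, and put the germ of a round positive hole along $\p B'$, compatibly with the orientation. The manifold $B\setminus\Int(B'\cup B'')$ deformation retracts to the union of $\p B$, $\p B'$ and an arc joining them. Hence the non-degenerate form extends over it. Make $\p B''$ an overtwisted negative boundary and apply Theorem \ref{thm:EM}(a), normalized so that the form on $\p R$ is the given one.
\end{proof}

The next lemma is the subtraction of a Weinstein $1$-handle; see \cite{We} and \cite[Section 2.3]{EM}.

\begin{lemma}\label{lm:merge}
Let $Y_1,Y_2$ be two negative boundary components of a symplectic manifold of dimension $\ge4$. Let $\ell$ be an embedded arc joining them, which follows Liouville trajectories near its ends. Then $Y_1\cup\ell\cup Y_2$ has an arbitrarily small regular neighborhood carrying a primitive of the symplectic form which agrees with the given ones near $Y_1\cup Y_2$, and whose Liouville field leaves through the rest of the boundary.

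In particular, two negative holes can be merged into one, which is formally trivial if both of them are.
\end{lemma}

\begin{proof}
By the contact Darboux theorem, the Liouville germs at the ends of $\ell$ are isomorphic to those at the ends of the core of a Weinstein $1$-handle. The isotropic neighborhood theorem and the connectedness of $Sp(2n-2)$ extend this to a symplectomorphism between neighborhoods of $\ell$ and of the core. Take the union of collars of $Y_1,Y_2$ with a thin handle, and use the Liouville form of the handle on the latter.
\end{proof}

\begin{lemma}\label{lm:cancel}
Suppose that a symplectic form with holes on a connected manifold $N$ of dimension $2n>4$ has a round positive hole and a round negative hole of equal volume. Then these two holes can be replaced by one negative hole, without changing the form near $\p N$ or near the other holes.
\end{lemma}

\begin{proof}
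Gluing the two spheres gives a symplectic form with holes on $N\#(S^1\times S^{2n-1})$. Take a circle $S^1\times\mathrm{pt}$ avoiding the remaining holes. It is isotropic, so it has a neighborhood $S^1\times D^{2n-1}\subset T^*S^1\times\C^{n-1}$ with an outward pointing Liouville field.

Replace this neighborhood by $R=D^2\times S^{2n-2}$. This surgery gives back $N$. The complement of a ball in $R$ deformation retracts to $\p R\cup(D^2\times\mathrm{pt})$, and $SO(2n)/U(n)$ is simply connected. Hence the germ along $\p R$ has a non-degenerate extension to this complement, and Lemma \ref{lm:fill}(a) applies to $R$.
\end{proof}

\begin{lemma}\label{lm:pack}
There is $\kappa=\kappa(n)>0$ with the following property. If $X$ is a compact symplectic $2n$-manifold and $0<w\le\kappa\int_X\om^n$, then for all large $j$ the interior of $X$ contains $j$ disjoint round Darboux balls of volume $w/j$.
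\end{lemma}

\begin{proof}
Choose finitely many disjoint Darboux charts covering more than half of the volume. The cubes of a sufficiently fine grid which lie in these charts still cover more than half of the volume. Inscribe a slightly smaller ball in each cube. Thus we can take $\kappa$ to be a quarter of the ratio between the volumes of a ball and of its circumscribed cube.
\end{proof}

\subsection{Sutured cobordisms with a negative end}

Let $R$ be a connected sutured cobordism of dimension $\ge4$, and let $\mu$ be a Liouville form near $\p R$ whose field enters through $\p_-R$ and leaves through $\p_+R$. Put
$$\widehat R=R\cup\big((-\infty,0]\times\p_-R\big),$$
and extend $\mu$ to the added end as $e^r\mu|_{\p_-R}$. The boundary of $\widehat R$ is $\p_+R\cup\big((-\infty,0]\times\p^2R\big)$.

\begin{lemma}\label{lm:sutured}
Suppose that $\p_+R$ is connected and overtwisted, and that $d\mu$ extends to a non-degenerate form on $R$. Then $\widehat R$ has a symplectic form with a single hole, negative and formally trivial, which equals $d\mu$ near $\p\widehat R$ and outside a compact set.
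\end{lemma}

\begin{proof}
Remove a ball $B$ from $\Int R$, and make $\p B$ an overtwisted negative boundary in the induced formal class. Theorem \ref{thm:EM}(b) gives a Liouville form $\Lambda$ on $R\setminus\Int B$ which induces the same contact structures on $\p_\pm R$ as $\mu$ does.

Near the suture, the Liouville flows of $\mu$ and $\Lambda$ define germs of contactomorphisms $g_0,g$ from $\p_-R$ to $\p_+R$, both equal to the identity on $\p^2R$. We claim that we may assume $g=g_0$.

Indeed, the group of contact germs along a hypersurface which fix it pointwise and preserve its sides is connected. The analogous space of smooth germs is contractible. The germs of contact forms with a given orientation and a given restriction to the hypersurface form a convex set. Finally, a family $\alpha_\tau$ in this set is induced, up to conformal factors, by isotopies fixing the hypersurface pointwise: in Moser's argument use a contact Hamiltonian $H_\tau$ with $H_\tau=0$ and $dH_\tau=-\dot\alpha_\tau$ along the hypersurface. Connectedness follows from the homotopy sequence of the resulting fibration. Therefore $g_0^{-1}g$ extends to a contactomorphism of $\p_-R$ isotopic to the identity, and reparametrizing by it proves the claim.

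Now complete $(R\setminus\Int B,\Lambda)$ by cylindrical ends. The completion contains the whole symplectizations of $\p_+R$ and $\p_-R$. Cut it along the graph of $\mu|_{\p_+R}$, and along a low level of the end over $\p B$. The result is diffeomorphic to $\widehat R\setminus\Int B$. Since $g=g_0$, the Liouville flows identify $\Lambda$ with $\mu$ near $\p\widehat R$ and far down the negative end.
\end{proof}

\section{Proof of Theorems \ref{thm:cob} and \ref{thm:main}}

Let $\Omega$ be a germ of a symplectic form along the boundary of a $2n$-ball $B$, $n>2$. It orients $B$ and has a primitive $\lambda$. The number
$$V(\Omega)=\int_{\p B}\lambda\wedge\Omega^{n-1}$$
does not depend on $\lambda$. Both theorems follow from the next statement.

\begin{theorem}\label{thm:ball}
If $V(\Omega)>0$, then $\Omega$ extends to $B$ as a symplectic form with a single hole, which is negative and has overtwisted boundary.
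\end{theorem}

\subsection{Reduction to a ball}

\begin{proof}[Deducing Theorem \ref{thm:main} from Theorem \ref{thm:ball}]
Suppose first that $\om$ exists. Let $B$ be a small ball around $p$ bounded by a level $\{s=\eps\}$ of the cone. Extend $\nu$ smoothly from $W\setminus\Int B$ to $W$. Then
$$\int_W\sigma^n=\int_W(\sigma+d\nu)^n=\int_{W\setminus B}\om^n+\vol(\eps\beta)>0.$$

Conversely, suppose that $\int_W\sigma^n>0$. Triangulate $W$ with $p$ inside a top simplex. Let $A\supset\p W$ be the $(2n-1)$-skeleton with the open faces dual to a maximal tree of the dual graph removed. Then $A$ has arbitrarily small neighborhoods whose complement is a ball containing $p$.

Choose a section of $J^1(T^*W)$ near $A$ whose formal exterior derivative is $\eta-\sigma$ and which vanishes near $\p W$. Apply the holonomic approximation theorem \cite[Theorem 3.1.1]{EMi} relative to $\p W$. After a $C^0$-small isotopy of $A$, it gives a $1$-form $\nu$, vanishing near $\p W$, such that $\Omega=\sigma+d\nu$ is $C^0$-close to $\eta$ near $A$. Thus near $A$ the form $\Omega$ is symplectic and linearly homotopic to $\eta$.

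Extend $\nu$ to $W$ by a cut-off. Then choose a ball $B\ni p$ whose complement is so thin a neighborhood of $A$ that the above holds on its closure and
$$V(\Omega)=\int_B\Omega^n=\int_W\sigma^n-\int_{W\setminus B}\Omega^n>0 .$$
Apply Theorem \ref{thm:ball} to $B$, and attach the negative half of the symplectization to the hole. We get a symplectic form $\om$ on $W\setminus p$ which has the required singularity and equals $\Omega$ outside $B$. Since $W\setminus p$ deformation retracts to $W\setminus\Int B$, the form $\om$ lies in the required cohomology and homotopy classes.
\end{proof}

\begin{proof}[Deducing Theorem \ref{thm:cob} from Theorem \ref{thm:main}]
By \eqref{eq:stokes}, (ii) implies (i). Assume (i), and choose $\eps_0>0$ such that $\vol(\eps_0\alpha_0)$ is smaller than the left-hand side of (i). Let $\lambda$ be a $1$-form which near $\p W$ is the symplectization of $\alpha_+,\alpha_-,\eps_0\alpha_0$. After a homotopy, $\eta=d\lambda$ near $\p W$.

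Let $\sigma$ be the sum of $d\lambda$ and a closed form representing $a$ with support in $\Int W$. Then $\int_W\sigma^n>0$, so Theorem \ref{thm:main} gives a form $\om$ on $W\setminus p$. Cut off its cone along the boundary of a small ball $B$. By the homotopy extension property, we may assume that $\eta=\om$ on $W\setminus\Int B$.

Apply Lemma \ref{lm:merge} to $Y_0$ and $\p B$, and let $R$ be the union of $B$ with the resulting neighborhood. On $R\setminus\Int B$ we have a primitive $\lambda_1$ of $\om$, equal to $\lambda$ near $Y_0$, whose Liouville field leaves through $\p_+R=\p R\setminus Y_0$. By Theorem \ref{thm:EM}(a), $\eta|_R$ is homotopic to $d\Lambda$, where $\Lambda$ is a Liouville form equal to $\lambda_1$ near $\p_+R$ and restricting to $\eps\alpha_0$ on $Y_0$.

Replace $\om$ by $d\Lambda$ on $R$. This gives a symplectic cobordism structure on $W$ homotopic to $\eta$. On $W\setminus\Int B$ we have changed the symplectic form by $d(\Lambda-\lambda_1)$ and the boundary primitive by $\Lambda-\lambda_1$, so the relative class is unchanged there. The restriction $H^2(W,\p W)\to H^2(W\setminus\Int B,\p W)$ is injective, and hence the relative class is $a$.
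\end{proof}

\subsection{Eliminating positive holes}

Theorem \ref{thm:ball} rests on two propositions. In both of them $n>2$.

\begin{prop}\label{prop:holes}
Every germ of a symplectic form along the boundary of a $2n$-ball extends to the ball as a symplectic form with holes.
\end{prop}

\begin{prop}\label{prop:split}
There is a constant $L=L(n)$ with the following property. For every $w>0$ and every integer $k\ge1$, the sphere $S^{2n}$ has a symplectic form with holes such that
\begin{itemize}
\item one of the negative holes is round of volume $w$;
\item there are exactly $k^n$ positive holes, each round of volume $Lw/k^n$.
\end{itemize}
\end{prop}

\begin{proof}[Deducing Theorem \ref{thm:ball} from Propositions \ref{prop:holes} and \ref{prop:split}]
Given a round positive hole of volume $w$ in $B$, we can glue it to the round negative hole of Proposition \ref{prop:split}. Smoothly this is a connected sum with $S^{2n}$. It replaces the given hole by $k^n$ round positive holes of volume $Lw/k^n$ and some negative holes. We call this operation \emph{$k$-splitting}.

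Put $V=V(\Omega)>0$, and extend $\Omega$ with holes by Proposition \ref{prop:holes}. Applying Lemma \ref{lm:fill}(b) inside each positive hole, we make all positive holes round. Splitting each of them with a large $k$, we arrange that
\begin{equation}\label{eq:small}
\text{every positive hole is round and has volume at most }\ \frac{\kappa V}{2L}.
\end{equation}

We now show how to lower the number of positive holes by one while keeping \eqref{eq:small}. Shrink the negative holes until their total volume is less than $V/2$. Let $X$ be the complement of the interiors of all the holes. By Stokes' theorem,
$$\int_X\om^n=V+\sum_{\text{positive holes}}\vol\ -\sum_{\text{negative holes}}\vol\ >\ \frac V2 .$$
Pick a positive hole, and let $w$ be its volume. By \eqref{eq:small} we have $Lw\le\kappa\int_X\om^n$. So for large $k$, Lemma \ref{lm:pack} gives $k^n$ disjoint round Darboux balls of volume $Lw/k^n$ in $\Int X$.

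Remove these balls, and $k$-split the chosen hole. We have created $k^n$ round negative holes and $k^n$ round positive holes, all of the same volume. Cancel them in pairs by Lemma \ref{lm:cancel}. The chosen positive hole is now gone, the other positive holes are unchanged, and all new holes are negative.

After finitely many such steps only negative holes remain. We may assume that there is at least one. Merge them by Lemma \ref{lm:merge}, and apply Lemma \ref{lm:fill}(a) inside the resulting hole to make its boundary overtwisted.
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}}\label{sec:torus}

Write $S^n=\R^n\cup\infty$ and $T^n=\R^n/\Z^n$, with coordinates $x$ and $\theta$. The bundle $TS^n\oplus\R^n$ is trivial. Hence $T^n\times S^n$ has a $T^n$-invariant non-degenerate form $\eta$, which we can take equal to $d(x\,d\theta)$ on $\{|x|\le2\}$. Put
$$R=T^n\times\big(S^n\setminus\{|x|<1\}\big),\qquad M=T^n\times\big(S^n\setminus\{|x|<\tfrac12\}\big).$$

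The Liouville field $x\,\p_x$ points into $R$. By Lemma \ref{lm:fill}(b), $M$ therefore has a symplectic form with one negative hole and one round positive hole, equal to $d(x\,d\theta)$ on $\{\frac12\le|x|\le1\}$. We fix this form once and for all, and denote the volume of its positive hole by $w_0$.

Pull the form back to the $k^n$-fold cover $M_k$ of $M$ in which $T^n$ is replaced by $\R^n/k\Z^n$. The holes are simply connected, so $M_k$ has exactly $k^n$ positive holes, each round of volume $w_0$.

The shell $\{\frac12<|x|<1\}\subset\R^n$ contains an open coordinate cube with some side $r=r(n)$. Its product with $(0,k)^n$ lies in $M_k$, and is a symplectic product of $n$ rectangles of area $kr$. Thus $M_k$ contains a round Darboux ball of volume $(kr/2)^n$. We remove it to get a round negative hole.

It remains to complete $M_k\cong T^n\times D^n$ to a sphere. Embed it into $\C^n\subset S^{2n}$ as a neighborhood of a product torus, equivariantly for the torus actions and preserving the orientation. The lift of $\eta$ and the standard form of $\C^n$ are both invariant on $M_k$. They are thus sections of a bundle over $D^n$ with connected fiber, and hence are homotopic through non-degenerate forms.

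Consequently the germ of $d(x\,d\theta)$ along $\p M_k$ extends to a non-degenerate form on $\C^n\setminus\Int M_k$. The field $x\,\p_x$ points out of $S^{2n}\setminus\Int M_k$, so Lemma \ref{lm:fill}(a) fills this manifold with one more negative hole.

Finally, multiply the form by the constant which gives the round negative hole volume $w$. Each positive hole then has volume $Lw/k^n$, where $L=(2/r)^nw_0$. \qed

\subsection{Multiplying by a disc}\label{sec:product}

In this section we show that an arbitrarily thin box, once holes are allowed in it, contains an arbitrarily deep box attached to its top face.

Let $U\subset\C^m$, $m\ge1$, be a product of discs and rectangles, with its radial Liouville form $\lambda_U$. A \emph{two-hole filling} of $U$ is a Liouville form $\lambda'$ on $U'=U\setminus\Int(B_+\cup B_-)$, equal to $\lambda_U$ near $\p U$, which makes $B_+$ a positive hole and $B_-$ a formally trivial negative hole.

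We write $D(c)$ for the disc of area $c$, with action-angle coordinates $v\in[0,c]$, $t\in S^1=\R/\Z$, and Liouville form $v\,dt$.

\begin{lemma}\label{lm:product}
Let $U'$ be a two-hole filling of $U$, and let $0<c<c'$. Then $U\times D(c')$ has a two-hole filling which contains $U'\times D(c)$ symplectically, by an embedding equal to the inclusion near $\p U\times D(c)$.
\end{lemma}

\begin{proof}
Write $c=v_0-\delta$, $c'=v_0+\delta$ and $u=v-v_0$. Put $Z_\pm=\p B_\pm$ and $\beta_\pm=\lambda'|_{Z_\pm}$. Near $Z_\pm$ we use the coordinate $s$ for which $\lambda'=s\beta_\pm$. For $C\ge1$, let $U'_C\cong U'$ be $U'$ with the piece $Z_+\times[1,C]$ of the symplectization attached.

\emph{Step 1. The region to be filled.} In $U\times[-\delta,\delta]$ take a tube $H\cong B_-\times[0,1]$ around a boundary-parallel arc. We require $H$ to join $B_-\times\{-\delta\}$ to $B_0\times\{-\delta\}$, where $B_0\subset\Int B_+$ is a smaller ball. Let $E$ be the closure of the complement of $H$, and put $R=E\times S^1$. The boundary of $E$ consists of four pieces:
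\begin{itemize}
\item $G_1$, the boundary of $U\times[-\delta,\delta]$ with the interiors of $B_\pm\times\{-\delta\}$ removed;
\item $G_2$, a collar of $Z_+$ in $B_+\times\{-\delta\}$;
\item $G_3$, the rest of $(B_+\setminus\Int B_0)\times\{-\delta\}$;
\item $G_4$, the lateral boundary of $H$.
\end{itemize}
Each piece is a copy of $S^{2m-1}\times[0,1]$, and its inclusion into $E\cong S^{2m-1}\times D^2$ is a homotopy equivalence. In particular, $E$ deformation retracts to $G_1\cup G_2\cup G_4$.

\emph{Step 2. A Liouville form near $\p R$.} Given $C\ge1$, we introduce corners and make the identifications
\begin{align*}
G_1&=(U'_C\times\{u=-\delta\})\cup(\p U\times[-\delta,\delta])\cup(U\times\{u=\delta\}),\\
G_2&=Z_+\times\{s=C,\ -\delta\le u\le C\},\\
G_4&=Z_-\times\{s=1,\ -\delta\le u\le C\}.
\end{align*}
We identify the neighborhoods of these faces in $E$ with their neighborhoods in $U'_C\times[-\delta,C]$, or in $U\times[-\delta,\delta]$ for the last two faces of $G_1$. On the products of these neighborhoods with $S^1$, put
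$$\mu=\lambda'+u\,dt,\qquad\text{respectively}\qquad\mu=\lambda_U+u\,dt .$$
The Liouville field of $\mu$ is the sum of $u\,\p_u$ and the Liouville field of the first factor. It leaves $R$ through $(G_1\cup G_2)\times S^1$ and enters through $G_4\times S^1$.

Suppose first that $C=1$. By Step 1, $d\mu$ extends to a non-degenerate form on $R$. This form induces an almost contact structure on $G_3\times S^1$, which is given by $s\beta_\pm+dt$ near the two ends. By Theorem \ref{thm:BEM}, it is homotopic relative to the ends to an overtwisted contact structure. Choose a contact form $\alpha$ for the latter, equal to $s\beta_\pm+dt$ near the ends.

For general $C$, equip $G_3\times S^1$ with the form $C\alpha$, prolonged at its $Z_-$ end by
$$\big(Z_-\times\{1\le s\le C\}\times S^1,\ s\beta_-+C\,dt\big).$$
At both ends this matches the restriction of $\mu$ to $\{u=C\}$. Extend $\mu$ to a neighborhood of $G_3\times S^1$ as the symplectization of this form, with the Liouville field pointing out of $R$.

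Now $R$ is a sutured cobordism with $\p_-R=G_4\times S^1$, and $\p_+R$ is connected and overtwisted. The form $d\mu$ has a non-degenerate extension to $R$ when $C=1$. The data depend continuously on $C$, so it has one for every $C$. We fix $C$ so large that
\begin{equation}\label{eq:C}
C\alpha+\tau\,dt\ \text{ is a contact form for all }\tau\in[0,v_0].
\end{equation}

\emph{Step 3. Filling $R$.} Put $K=v_0+C$, and consider
$$X=\big(U'_C\times D(c)\big)\ \cup\ R\ \cup\ \big(Z_-\times(0,1]\times D(K)\big).$$
The first and third pieces carry the forms $d(\lambda'+v\,dt)$ and $d(s\beta_-+v\,dt)$. They are glued to each other along $Z_-\times\{s=1\}\times D(c)$. They are glued to $R$ along $U'_C\times\p D(c)$ and $G_4\times S^1$ respectively. Their forms agree with $d\mu$ along these faces.

Identify $Z_-\times(0,1]$ with $B_-$ minus its center, and $H$ with $B_-\times[-\delta,C]$. Then
$$B_-\times D(K)=\big(B_-\times D(c)\big)\cup\big(H\times S^1\big).$$
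Thus $X$ is smoothly $U\times D(c')$ with two sets removed: the interior of the ball $B_+\times D(c)$, and the central disc $\{s=0\}$ of $B_-\times D(K)$.

In the third piece, the Liouville flow of $\mu=s\beta_-+u\,dt$ is $(s,u)\mapsto(e^rs,e^ru)$. Hence the negative end of $\widehat R$ is the wedge
$$\{0<s\le1,\ -\delta s\le u\le Cs\}\subset X.$$
Apply Lemma \ref{lm:sutured} to $\widehat R\subset X$, and keep the given forms on the rest of $X$. We get a symplectic form on $X$ with one formally trivial negative hole. It is unchanged on $U'_C\times D(c)$, near $\p X$, and on the part $\{s\le4\eps\}$ of the third piece, for some small $\eps>0$.

The part of $\p X$ facing $B_+\times D(c)$ consists of three hypersurfaces: $Z_+\times\{s=C\}\times D(K)$, the hypersurface carrying $C\alpha$, and $Z_-\times(0,C]\times\p D(K)$. Near them we use the primitive $\mu+v_0\,dt$. Near the first and the third it equals $s\beta_\pm+v\,dt$, which is smooth across $v=0$ and has the outward Liouville field $s\,\p_s+v\,\p_v$. On the second, the Liouville field of $\mu+\tau\,dt$ points outward for $\tau=0$. By \eqref{eq:C} it stays transverse up to $\tau=v_0$, and so still points outward.

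\emph{Step 4. Separating the missing disc from the boundary.} Consider $F=\{0\le s\le4\eps\}\times S^1\subset B_-\times\p D(K)$. Since $B_-$ is formally trivial, the form $s\beta_-+K\,dt$ on $\{s\ge\eps\}$ extends to $F$ as a product almost contact structure. By Theorem \ref{thm:BEM}, it extends to a contact form $\gamma$ in the same relative homotopy class.

Remove the part $\{s<2\eps\}$ of the third piece from $X$. Glue in $([\frac12,1]\times F,\,d(\rho\gamma))$, where $\rho\in[\frac12,1]$, by identifying its points with $\rho s\ge2\eps$ with points of $X$ through
$$(\rho,s,t)\longmapsto(\rho s,\ v=\rho K,\ t).$$
This map is the identity on the factor $Z_-$, and it pulls $s\beta_-+v\,dt$ back to $\rho\gamma$. We have thereby filled the region $\{s\le2\eps,\ K/2\le v\le K\}$.

The ball $B_+\times D(c)$ is now a positive hole. The remaining ball $\{s\le2\eps\}\times D(K/2)$ is disjoint from it and is a negative hole, because the Liouville field leaves it through both faces $\{s=2\eps\}$ and $\{\rho=\frac12\}$. By the choice of the homotopy class of $\gamma$, this hole is formally trivial.

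Merge the two negative holes by Lemma \ref{lm:merge}, along an arc avoiding $U'_C\times D(c)$. We are left with a ball of dimension $2m+2\ge4$ with two holes. Its second cohomology relative to the boundary vanishes. So the primitives given near its boundary components extend to a global one, which is the required two-hole filling.
\end{proof}

Let $P_0\subset\Int P$ be concentric closed polydiscs in $\C^{n-1}$. For $\eps,h>0$ consider the following rectangles in the $(x,y)$-plane:
$$Q=[-2,2]\times[-\eps,0],\qquad Q_0=[-1,1]\times[-h,0].$$

\begin{cor}\label{cor:deep}
For all $\eps,h>0$ there is a symplectic form with holes on $Q\times P$, standard near the boundary, and a symplectic embedding $e$ of $Q_0\times P_0$ into the complement of the holes. The embedding is the identity near the face $\{y=0\}$ and maps all other points to the interior.
\end{cor}

\begin{proof}
Remove two discs from $Q$, and give the remaining surface $Q'$ an area form which is standard near $\p Q$ and has total area greater than $4\eps+2h$. Write this area as $4\eps+b_+-b_-$ with $b_\pm>0$. By Stokes' theorem, the form has a primitive making $Q'$ a two-hole filling with holes of volumes $b_\pm$.

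Since $Q_0$ has area $2h$, it has an area-preserving embedding into $Q'$ which is the identity near the top edge and maps all other points to the interior. Now apply Lemma \ref{lm:product} once for each of the $n-1$ factors of $P$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:holes}}

Let $Y=S^{2n-1}$, which we identify with $Y\times0\subset Y\times\R$. For germs $\Omega,\Omega'$ of symplectic forms along $Y$, write $\Omega\preceq\Omega'$ if for every sufficiently small $\delta>0$ there is a symplectic form with holes on $Y\times[-\delta,0]$ which equals $\Omega$ near $Y\times\{-\delta\}$ and $\Omega'$ near $Y\times0$. This relation is transitive, because the second modification can be made in a collar on which the first one equals $\Omega'$.

A \emph{box} for $\Omega$ is a Darboux chart $[-2,2]\times[-h,h]\times P$ which meets $Y\times(-\infty,0]$ exactly in $\{y\le0\}$. Its \emph{inner part} is $[-1,1]\times[-h,h]\times P_0$. By Darboux's theorem for hypersurfaces, every point of $Y$ is the center of a box, and boxes persist under $C^\infty$-small changes of the form.

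\begin{lemma}\label{lm:move}
If a diffeomorphism $\psi$ is supported in the interior of the inner part of a box for $\Omega$, then $\Omega\preceq\psi^*\Omega$.
\end{lemma}

\begin{proof}
Given $\delta$, choose $\eps<h$ so small that the part $Q\times P$ of the box lies in $Y\times(-\delta,0]$. On this part, replace $\Omega$ by the form of Corollary \ref{cor:deep}, and call the result $\om$. Extend $e$ by the identity on $\{y\ge0\}$. This gives an embedding $\bar e$ of the whole inner part, with $\bar e^*\om=\Omega$.

Let $\psi'$ be $\bar e\circ\psi\circ\bar e^{-1}$, extended by the identity. Its support avoids the holes and $Y\times(-\infty,-\delta]$. Since $\bar e$ is the identity near $Y$ and sends no other points to $Y$, we have $(\psi')^*\om=\psi^*\Omega$ near $Y$. Hence the restriction of $(\psi')^*\om$ to $Y\times[-\delta,0]$ is the required form.
\end{proof}

\begin{lemma}\label{lm:path}
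If $\Omega_\tau$, $\tau\in[0,1]$, is a smooth path of symplectic forms near $Y$, then $\Omega_0\preceq\Omega_1$.
\end{lemma}

\begin{proof}
Fix $\tau_0$. Cover $Y$ by open sets $O_1,\dots,O_N$, each relatively compact in the interior of the inner part of a box for $\Omega_{\tau_0}$. These sets keep this property for all symplectic forms $C^\infty$-close to $\Omega_{\tau_0}$.

Let $\tau,\tau'$ be close to $\tau_0$. All the forms are exact. So Moser's argument and a cut-off give a diffeomorphism $\psi$, $C^\infty$-close to the identity and supported in a fixed compact subset of $\bigcup O_j$, such that $\Omega_{\tau'}=\psi^*\Omega_\tau$ near $Y$. Using a partition of unity, write $\psi=\psi_1\circ\dots\circ\psi_N$, with each $\psi_j$ close to the identity and supported in $O_j$. Lemma \ref{lm:move} gives
$$\Omega_\tau\preceq\psi_1^*\Omega_\tau\preceq\psi_2^*\psi_1^*\Omega_\tau\preceq\dots\preceq\psi^*\Omega_\tau=\Omega_{\tau'}.$$
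The lemma follows by compactness of $[0,1]$ and transitivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holes}]
Regard the given germ as a symplectic form $\Omega_1$ on a two-sided collar $Y\times\R$ of $\p B$, with the coordinate $r\in\R$ increasing outward. By Theorem \ref{thm:BEM}, there is a contact form $\beta$ on $Y$ such that $\Omega_0=d(e^r\beta)$ is homotopic to $\Omega_1$ through non-degenerate forms.

On an open manifold, cohomologous symplectic forms which are homotopic through non-degenerate forms are homotopic through symplectic forms. This is Gromov's theorem \cite{Gr69}; see \cite[Section 10.2]{EMi}. Hence $\Omega_0\preceq\Omega_1$ by Lemma \ref{lm:path}.

We obtain a symplectic form with holes on a collar $Y\times[-\delta,0]\subset B$, equal to $\Omega_1$ near $\p B$ and to $d(e^r\beta)$ near the inner boundary. The rest of $B$ is one more negative hole.
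\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} M. Bertelson and G. Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, preprint, 2021.

\bibitem{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem{Ca} A. Cannas da Silva, \emph{Fold-forms for four-folds}, J. Symplectic Geom. 8 (2010); arXiv:0909.4067.

\bibitem{CoEt} J. Conway and J. B. Etnyre, \emph{Contact surgery and symplectic caps}, Bull. Lond. Math. Soc. 52 (2020); arXiv:1811.00387.

\bibitem{El89} Y. Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989), 623--637.

\bibitem{EMi} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, AMS, 2002.

\bibitem{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

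\bibitem{EH} J. B. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002), 31--39.

\bibitem{GK} D. T. Gay and R. Kirby, \emph{Constructing symplectic forms on 4-manifolds which vanish on circles}, Geom. Topol. 8 (2004), 743--777.

\bibitem{GT} F. Gironella and L. Toussaint, \emph{Existence of conformal symplectic foliations on closed manifolds}, arXiv:2111.00550.

\bibitem{Gr69} M. Gromov, \emph{Stable mappings of foliations into manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969), 707--734.

\bibitem{Gr85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{Ki} R. Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. 89 (1969), 575--582.

\bibitem{La} O. Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020); arXiv:1810.11728.

\bibitem{MR} T. Mrowka and Y. Rollin, \emph{Legendrian knots and monopoles}, Algebr. Geom. Topol. 6 (2006), 1--69.

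\bibitem{We} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.

\end{thebibliography}
\end{document}
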